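# Log-concavity of the length of the longest increasing subsequence via a hypergeometric tau function of the Toda lattice

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $p_{n,k}$ count the permutations of $n$ letters whose longest increasing subsequence has length $k$. Chen conjectured that $p_{n,k}$ is log-concave in $k$. We prove this, in a stronger form, for all sufficiently large $n$ and all $k$. The generating series of these numbers is a hypergeometric tau-function, with $k$ as the discrete Toda variable. The Toda flow in complex time carries the inequality from the series to its coefficients.

## 1 Introduction

Increasing subsequences of permutations are a meeting point of combinatorics, random matrix theory and soliton theory. Let $p_{n,k}$ be the number of permutations of $n$ letters whose longest increasing subsequence has length $k$. Schensted [2] expressed these numbers through Young tableaux. Logan and Shepp, and Vershik and Kerov [3], found that the typical length is $2\sqrt n$. Baik, Deift and Johansson [4] proved that the fluctuations have order $n^{1/6}$ and follow the Tracy–Widom law [5]. These theorems describe sums of many $p_{n,k}$ and say little about neighbouring terms. In 2008 Chen [6] conjectured that
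$$p_{n,k}^2\ \ge\ p_{n,k-1}\,p_{n,k+1}\qquad(2\le k\le n-1).\tag{1}$$

Bóna, Lackner and Sagan [7] proved analogues of (1) for special classes of permutations, and Novak and Rhoades [8] proposed a representation-theoretic refinement. The closest result is due to Baslingker and Krishnapur [9], who proved log-concavity when $n$ is replaced by a Poisson random variable. The usual passage from a Poisson size to a fixed size [10] is too coarse to preserve (1). Finer saddle point formulas were developed by Bornemann [11]. His expansions concern the Tracy–Widom window and assume a hypothesis on the complex zeros of a generating series. To our knowledge, even unimodality of $p_{n,k}$ for large $n$ has remained open.

Here we prove (1) for all sufficiently large $n$, simultaneously for all $k$. The proof gives no numerical threshold, so finitely many values of $n$ remain undecided.

The main tool is the idea of Orlov and Scherbin [1]: a series of Schur functions weighted by content products is a Toda tau-function, and the lattice variable shifts the contents. We apply it to the permutations with length *exactly* $k$. The Toda equation then identifies the Poissonized log-concavity ratio with a variance. It also extends real estimates to complex times, which gives a local limit theorem precise enough for (1).

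## 2 Notations

For a partition $\lambda$ let $|\lambda|$ be its size, $l(\lambda)$ its number of parts, $H_\lambda$ the product of its hook lengths, and $s_\lambda$ the Schur function. The content of the box $(i,j)$ is $j-i$. If $l(\lambda)\le k$ and $h_i=\lambda_i+k-i$, then [12]
$$\frac1{H_\lambda}=\frac{\prod_{i<j\le k}(h_i-h_j)}{\prod_{i\le k}h_i!},\qquad s_\lambda(1^k)=\frac1{H_\lambda}\prod_{(i,j)\in\lambda}(k+j-i).\tag{2}$$
For a matrix $A$ one has $e^{a\operatorname{tr}A}=\sum_\lambda a^{|\lambda|}s_\lambda(A)/H_\lambda$. The weights $m!/H_\nu^2$ form the Plancherel probability measure on partitions $\nu$ of $m$.

By Schensted's theorem and transposition of diagrams,
$$Z_k(x):=\sum_n\frac{p_{n,k}}{n!^2}\,x^n=\sum_{l(\lambda)=k}\frac{x^{|\lambda|}}{H_\lambda^2},\qquad Z_0=1.\tag{3}$$
These functions are entire, and $D_k:=Z_0+\dots+Z_k\to e^x$ as $k\to\infty$. For $a>0$ we put
$$x=a^2,\qquad L=a^{1/3},\qquad t_k=\frac{k-2a}{L},\qquad G_k=G_k(a)=\log\frac{Z_k(x)^2}{Z_{k-1}(x)Z_{k+1}(x)}.$$
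Let $X_k$ be the random integer with
$$\mathbb P(X_k=n)=\frac{p_{n,k}\,x^n}{n!^2\,Z_k(x)}.\tag{4}$$
Its mean is $\mu_k=x\partial_x\log Z_k$ and its variance is $\sigma_k^2=\sigma_k^2(a)=(x\partial_x)^2\log Z_k$.

We recall two known results. The first combines Gessel's determinant with the discrete Painlevé II equation, which is the string equation of the unitary matrix model. Here $I_j$ is the modified Bessel function.

**Lemma 1** [13, 14]. *One has $D_k(a^2)=\det(I_{i-j}(2a))_{i,j=1}^k$. Put $v_0=1$ and $v_k=\det(I_{i-j+1}(2a))_{i,j=1}^k/D_k$. Then for $k\ge1$*
$$1-v_k^2=\frac{D_{k-1}D_{k+1}}{D_k^2},\qquad v_{k+1}+v_{k-1}=b_kv_k,\qquad b_k:=\frac{k}{a(1-v_k^2)}.\tag{5}$$

The references use variables that differ from $v_k$ by an alternating sign. By the Cauchy–Binet formula the numerator of $v_k$ equals $\sum_{l(\nu)\le k}a^{2|\nu|+k}/(H_\nu H_{\nu+1^k})$. Hence $0<v_k<1$ for $k\ge1$. Also $v_k\to0$ as $k\to\infty$, because $D_k\to e^x$.

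**Lemma 2** [15]. *The equation $q''=tq+2q^3$ has exactly one solution on $\mathbb R$ with $q\to0$ as $t\to+\infty$ and $q\sim\sqrt{-t/2}$ as $t\to-\infty$. This solution is positive, and $q\sim\mathrm{Ai}$, $q'\sim\mathrm{Ai}'$ as $t\to+\infty$.*

We put $R(t)=\int_t^\infty q^2$. Differentiation shows that $R=q'^2-tq^2-q^4$. The Tracy–Widom distribution function is $F(t)=\exp(-\int_t^\infty R)$.

The letter $C$ denotes a positive constant that may change from line to line. Asymptotic statements are made along arbitrary sequences of parameters. They are therefore uniform, and in proving them we may pass to subsequences.

## 3 Hypergeometric tau-function and log-concavity

### 3.1 The tau-function and its matrix integral

Let
$$r(j)=\Big(\frac j{j+1}\Big)^2\quad(j\ge0),\qquad r(j)=0\quad(j<0).$$
The series of [1], with both sets of times equal to $(a,0,0,\dots)$, is
$$\tau_k(x)=\sum_\nu r_\nu(k)\,\frac{x^{|\nu|}}{H_\nu^2},\qquad r_\nu(k)=\prod_{(i,j)\in\nu}r(k+j-i).$$
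Only partitions with $l(\nu)\le k$ contribute, and $1\le\tau_k(x)\le e^x$ for $x\ge0$.

**Proposition 1.** *For $k\ge1$,*
$$Z_k=\frac{x^k}{k!^2}\,\tau_k,\qquad \sigma_k^2=(x\partial_x)^2\log Z_k=x\,\frac{Z_{k-1}Z_{k+1}}{Z_k^2}=a^2e^{-G_k}.\tag{6}$$

*Proof.* Removing the first column of a partition $\lambda$ with $k$ parts leaves a partition $\nu$ with $l(\nu)\le k$, and $H_\lambda=H_\nu\prod_{i\le k}(\nu_i+k-i+1)$. The product defining $r_\nu(k)$ telescopes in each row:
$$r_\nu(k)=\frac{k!^2}{\prod_{i\le k}(\nu_i+k-i+1)^2}.$$
This proves the first formula.

The second formula is then the bilinear Toda equation of [1]. It can also be checked directly. By (2) and Cauchy–Binet,
$$T_k:=x^{k(k-1)/2}Z_k=\det\big((x\partial_x)^{i+j}Z_1\big)_{i,j=0}^{k-1}.$$
Jacobi's determinant identity gives $(x\partial_x)^2\log T_k=T_{k-1}T_{k+1}/T_k^2$, which is (6). ∎

**Example 1.** For $k=1$ we have $Z_1=x+x^2/4+\cdots$ and $Z_2=x^2/4+\cdots$. Both sides of the Toda equation begin with $x/4$.

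The next bound comes from a matrix integral. Similar character expansions were used by Rains for unitary matrices and by Novak for their truncations [16].

**Proposition 2.** *For $x>0$ and $|\theta|\le\pi$,*
$$|\tau_k(xe^{i\theta})|\le\tau_k(x)^{\cos(\theta/2)}.\tag{7}$$

*Proof.* Let $U_1,U_2$ be independent Haar matrices in $U(k+1)$. Put $P=\mathrm{diag}(1,\dots,1,0)$ and $A=U_1PU_2P$. For partitions with at most $k+1$ parts, Schur orthogonality gives
$$\int s_\lambda(UB)\overline{s_\nu(UB)}\,dU=\delta_{\lambda\nu}\frac{s_\nu(BB^*)}{s_\nu(1^{k+1})},\qquad \int s_\nu(PUPU^*)\,dU=\frac{s_\nu(1^k)^2}{s_\nu(1^{k+1})}.$$
Take $B=PU_2P$ and use (2). This yields $\mathbb E\,s_\lambda(A)\overline{s_\nu(A)}=\delta_{\lambda\nu}r_\nu(k)$.

So the bounded real random variable $Y=\operatorname{tr}A+\overline{\operatorname{tr}A}$ satisfies $\tau_k(z^2)=\mathbb Ee^{zY}$ for all complex $z$. By Jensen's inequality,
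$$|\tau_k(xe^{i\theta})|\le\mathbb Ee^{a\cos(\theta/2)Y}\le(\mathbb Ee^{aY})^{\cos(\theta/2)}.\qquad∎$$

### 3.2 The string equation and asymptotics at real times

We need only rough bounds on $v_k$, and the maximum principle supplies them. Sharper estimates follow from the Riemann–Hilbert analysis of [4].

**Lemma 3.** *For large $a$ and all $k\ge0$,*
$$\Big|v_k^2-\Big(1-\frac k{2a}\Big)_+\Big|\le\frac C{L^2},\qquad v_k\le\frac CL\,e^{-t_k}.\tag{8}$$

*Proof.* Put $w_j=\cosh((j-k)/L)$ and $j_0=2a\cosh(1/L)=2a+O(L)$. Choose $j\ge0$ maximizing $v_j/w_j$. If $j\ge1$, then $v_{j\pm1}/v_j\le w_{j\pm1}/w_j$, so $b_j\le2\cosh(1/L)$. This means $v_j^2\le1-j/j_0$, which also holds for $j=0$. Therefore
$$v_k^2\le\frac{v_j^2}{w_j^2}\le\frac{j_0-j}{j_0w_j^2}.$$
Since $j_0-j\le(j_0-k)_++Lw_j$, we get $v_k^2\le(1-k/2a)_++CL^{-2}$. Since $w_j\ge\frac12e^{(k-j)/L}$, we also get
$$v_k^2\le\frac4{j_0}(j_0-j)e^{-2(j_0-j)/L}\,e^{-2(k-j_0)/L}\le CL^{-2}e^{-2t_k}.$$

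For the lower bound let $1\le k\le2a$, $N=\lceil L\rceil$ and $w_j=\cos(\pi(j-k)/2N)$. Maximize $w_j/v_j$ over $j\ge0$ with $|j-k|\le N$. The maximum is at least $1/v_k>1$. So it is attained at some $j\ge1$ with $|j-k|<N$, and $v_j\le v_k$. At this point $b_j\ge2\cos(\pi/2N)$, whence
$$1-v_k^2\le1-v_j^2\le\frac{k+N}{2a\cos(\pi/2N)}\le\frac k{2a}+\frac C{L^2}.\qquad∎$$

**Proposition 3.** *Let $a\to\infty$ and $k\ge1$.*

*(a) If $t_k\to-\infty$, then $G_k=\log(2a/k)+o(1-k/2a)$.*

*(b) If $t_k\to t\in\mathbb R$, then $L^2G_k\to V(t):=-(\log F')''(t)$, and $V(t)>0$.*

*(c) If $t_k\to+\infty$, then $G_k\sim2/\sqrt{k^2-4a^2}$.*

*Proof.* Put $g_j=-\log(1-v_j^2)$, $R_k=\sum_{j\ge k}g_j$ and $S_k=Z_k/D_k$. By (5), $D_{k-1}/D_k=e^{-R_k}$. So $S_k=1-e^{-R_k}$ for $k\ge1$, and $S_0=1$. Define
$$u_k=\frac{S_k}{S_{k+1}}-1=\frac{v_k^2}{e^{R_{k+1}}-1}\qquad(k\ge0).$$
Then for $k\ge1$
$$G_k=g_k+\log\frac{S_k^2}{S_{k-1}S_{k+1}}=g_k+\log\frac{1+u_k}{1+u_{k-1}},\qquad \frac{u_k}{u_{k-1}}=\frac{v_k^2}{v_{k-1}^2}\,e^{g_k}(1+u_k).\tag{9}$$

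**(a)** Let $y=2a-k$, so that $y/L\to\infty$. By (8), $v_j^2\sim y/2a$ for $j\ge0$ with $|j-k|\le L$. Hence $b_k=(v_{k+1}+v_{k-1})/v_k\to2$. For $a\le j\le2a$, (8) gives the sharper estimate $b_j=2+O(L^{-2})$. Using the first estimate when $k<a$ and the second otherwise, we find
$$g_k=\log(2a/k)+\log(b_k/2)=\log(2a/k)+o(y/a).$$
By (9) it remains to show that $u_k-u_{k-1}=o(y/a)$.

Summing (8) over $k<j\le k+y/2$ gives $R_{k+1}\ge y^2/(Ca)$. Therefore $u_{k-1},u_k\le C/y$, which suffices if $y^2/a\to\infty$.

Suppose instead that $y=O(\sqrt a)$. On $|j-k|\le L$ the sequence $v_j$ is $O(v_k)$, and its second differences $(b_j-2)v_j$ are $O(v_k/L^2)$. Its first differences are thus $O(v_k/L)$. Now (9) gives $u_k/u_{k-1}=1+O(1/L)$. So $u_k-u_{k-1}=O(1/(Ly))=o(y/a)$.

**(b)** Equation (5) can be written as
$$L^3(v_{j+1}-2v_j+v_{j-1})=\frac{t_j+2(Lv_j)^2}{1-v_j^2}\,Lv_j.$$
Regard $Lv_j$ as a function of $t_j$. By (8), this function and its second difference quotients are bounded on compact sets. Along subsequences it therefore converges locally uniformly, together with its first difference quotients, to a nonnegative solution of $q''=tq+2q^3$. By (8), every such limit satisfies the boundary conditions of Lemma 2, so it equals $q$.

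The exponential bound in (8) gives $LR_k\to R(t)$. Hence
$$L^2g_k\to q^2,\qquad Lu_k\to\frac{q^2}R,\qquad L\log\frac{u_k}{u_{k-1}}\to\frac{2q'}q+\frac{q^2}R.$$
By (9), $L^2G_k\to q^2+(q^2/R)'$. This equals $V$, because $F'=FR$.

To see that $V>0$, write $V=q^2Q/R^2$ with $Q=R^2+2Rq'/q+q^2$. Then
$$Q'=2R\big(t+q^2-(q'/q)^2\big)=-2R^2/q^2<0.$$
By Lemma 2, $Q\to0$ at $+\infty$. Hence $Q>0$.

**(c)** Put $d_j=\sqrt{j^2-4a^2}$ and $d=d_k$. The following estimates are uniform in $j\ge k-1$. We have $2L^2\sqrt{t_j}\le d_j\le CL^2t_j$. So (8) gives $g_j=o(1/d_j)$ and $0<b_j-2\le CL^{-2}t_j$. Summing (5),
$$0<v_j-v_{j+1}=\sum_{i>j}(b_i-2)v_i\le CL^{-2}t_je^{-t_j}.$$
Since $ab_j=j+jv_j^2/(1-v_j^2)$ and $j\le CL^3t_j$, it follows that
$$a(b_{j+1}-b_j)=1+O(t_j^2e^{-2t_j})=1+o(1).$$

By (5), the quantity $v_j^2-v_{j-1}v_{j+1}$ decreases by $(b_{j+1}-b_j)v_jv_{j+1}$ when $j$ increases by one. With $\rho_j=v_{j+1}/v_j<1$, summation gives
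$$1-\frac{\rho_j}{\rho_{j-1}}=\frac{1+o(1)}a\sum_{i\ge j}\frac{v_iv_{i+1}}{v_j^2}.\tag{10}$$
In particular $\rho_j$ decreases. Hence $\rho_j+1/\rho_j\ge\rho_j+1/\rho_{j-1}=b_j\ge j/a$, and the sum in (10) is at most $\rho_j/(1-\rho_j^2)\le a/d_j$. Since $a/d=o(L)$, we obtain
$$0<\log\frac{\rho_{j-1}}{\rho_j}\le\frac2d\quad(j\ge k),\qquad L(1-\rho_k)\to\infty.\tag{11}$$
Moreover $\rho_k+1/\rho_k=b_{k+1}+\rho_k-\rho_{k+1}=k/a+O(L^{-2})$, while $k/a-2=t_kL^{-2}$. Thus $1/\rho_k-\rho_k\sim d/a$.

We have $v_{k+i}\le\rho_k^iv_k$ for all $i\ge0$. Since $L^2=o(d)$, (11) shows that $v_{k+i}\sim\rho_k^iv_k$ for $0\le i\le L+1$. It also shows that the terms with $i>L$ are negligible in $\sum\rho_k^{2i}$ and in $\sum(i+1)\rho_k^{2i}$. So for $j=k$ the sum in (10) is equivalent to $\rho_k/(1-\rho_k^2)\sim a/d$. As the sequence of parameters was arbitrary,
$$\log(\rho_{j-1}/\rho_j)\sim1/d_j\quad\text{uniformly in }j\ge k.$$

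Now put $\omega_j=S_j-S_{j+1}=v_j^2e^{-R_{j+1}}$ and $\kappa_j=\omega_{j+1}/\omega_j=\rho_j^2e^{g_{j+1}}$. Then $\omega_j\sim v_j^2$ and $\log(\kappa_{j-1}/\kappa_j)\sim2/d_j$. We have
$$S_k^2-S_{k-1}S_{k+1}=\omega_kS_k-\omega_{k-1}S_{k+1}=\omega_k\sum_{i\ge0}\omega_{k+i}\Big(1-\frac{\kappa_{k+i}}{\kappa_{k-1}}\Big).$$
The last factor lies between $0$ and $3(i+1)/d$, and it is equivalent to $2(i+1)/d$ for $i\le L$. Consequently
$$1-\frac{S_{k-1}S_{k+1}}{S_k^2}\sim\frac2d\cdot\frac{\sum(i+1)\rho_k^{2i}}{\big(\sum\rho_k^{2i}\big)^2}=\frac2d.$$
Together with (9) and $g_k=o(1/d)$, this proves (c). ∎

**Remark 1.** Log-concavity of $F'$ is a theorem of [9]. The use of Painlevé II for this question goes back to an argument of Deift reported in [7]. We included the short calculation in (b) because strict positivity is needed.

**Lemma 4.** *Let $a\to\infty$ and $k\ge1$. Then:*

*(i) $\sigma_k^2(a)\sim a\min(a,k/2)$.*

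*(ii) $G_k\ge(2-o(1))/k$.*

*(iii) If $G_k(a)\to0$, then eventually $k\ge a$, and $G_j(a')\sim G_k(a)$ whenever $j-k=o(L)$ and $a'-a=o(L)$.*

*(iv) If $k\ge2$, then $G_{k\pm1}\sim G_k$.*

*Proof.* We may assume that one of the three cases of Proposition 3 holds. Statement (i) follows from (6). In case (a), $G_k\sim\log(2a/k)$. In cases (a) and (b), $kG_k\to\infty$. In case (c), $d\le k$. This gives (ii).

If $G_k\to0$ in case (a), then $k\sim2a$ and $G_k\sim(2a-k)/2a$. The changes allowed in (iii) move $t_k$ by $o(1+|t_k|)$, so they preserve each of the three asymptotic expressions. This proves (iii), and also (iv) when $G_k\to0$.

If $G_k$ stays away from zero, we are in case (a). Replacing $k$ by $k\pm1$ then changes $\log(2a/k)$ by $O(1/k)=o(G_k)$, which completes (iv). ∎

### 3.3 The Toda flow in complex time

To pass to a fixed $n$ we need a local limit theorem whose error is smaller than $G_k$, even when $G_k$ tends to zero.

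**Proposition 4.** *Let $a\to\infty$, $1\le k=o(a^2)$ and $\varepsilon=\min(1,G_k)$. Then*
$$\max_n\mathbb P(X_k=n)\le\frac{1+o(\varepsilon)}{\sqrt{2\pi}\,\sigma_k}.$$
*If $\mu_k$ is an integer, then $\mathbb P(X_k=\mu_k)=(1+o(\varepsilon))/(\sqrt{2\pi}\,\sigma_k)$.*

*Proof.* Write $\sigma=\sigma_k(a)$ and $\varphi(\theta)=\mathbb Ee^{i\theta(X_k-\mu_k)}$. By Fourier inversion it suffices to prove
$$\int_{-\pi}^\pi\varphi\,d\theta=\frac{\sqrt{2\pi}}\sigma(1+o(\varepsilon)),\qquad\int_{-\pi}^\pi|\varphi|\,d\theta=\frac{\sqrt{2\pi}}\sigma(1+o(\varepsilon)).\tag{12}$$

*Step 1: a bound on the whole circle.* The function $\xi\mapsto\log\tau_k(xe^\xi)$ is nonnegative and increasing. Its second derivative is $\sigma_k^2(ae^{\xi/2})$, which is at least $\sigma^2/C$ on $[-1,0]$ by Lemma 4(i). Hence $\log\tau_k(x)\ge\sigma^2/C$, and (7) gives
$$|\varphi(\theta)|\le e^{-\sigma^2\theta^2/C}\qquad(|\theta|\le\pi).\tag{13}$$

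*Step 2: $\varepsilon$ stays away from zero.* For real $z$, the second derivative of $\log\mathbb Ee^{z(X_k-\mu_k)/\sigma}$ is $\sigma_k^2(ae^{z/2\sigma})/\sigma^2$. By Lemma 4(i) it tends to $1$ locally uniformly. So $(X_k-\mu_k)/\sigma$ converges in law to a standard Gaussian. Dominated convergence with (13) gives (12).

*Step 3: $\varepsilon=G_k\to0$.* Now $\sigma^2=a^2e^{-\varepsilon}$, and $a^{-2}=o(\varepsilon)$ by Lemma 4(ii). Put
$$\Lambda=\log(1/\varepsilon),\qquad J=\lceil\Lambda^3\rceil,\qquad\psi_j(z)=G_j(ae^{z/2a})-\varepsilon.$$
Note that $\Lambda=O(\log a)$, so $J=o(L)$. By (6),
$$\partial_z^2\log Z_j(xe^{z/a})=e^{z/a-\varepsilon-\psi_j(z)}.\tag{14}$$
Taking second differences in $j$ gives the Toda lattice
$$\psi_j''=e^{z/a-\varepsilon}\big(2e^{-\psi_j}-e^{-\psi_{j-1}}-e^{-\psi_{j+1}}\big).\tag{15}$$

By Lemma 4(iii), $\psi_j(z)=o(\varepsilon)$ uniformly for $|j-k|\le J+1$ and $0\le z\le1$. By (15), the same holds for $\psi_j''$ when $|j-k|\le J$. Taylor's formula then gives a number $\eta=o(\varepsilon)$ such that
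$$|\psi_j(0)|\le\eta,\qquad|\psi_j'(0)|\le\eta\qquad(|j-k|\le J).$$

Consider (15), for all $j\in\mathbb Z$, as a holomorphic differential equation in $\ell^\infty(\mathbb Z)$. Let $\tilde\psi$ be the solution with the initial data above for $|j-k|\le J$ and zero initial data elsewhere. While $\|\tilde\psi\|\le1$ and $|z|\le\Lambda/4$, the right side of (15) has norm at most $16\|\tilde\psi\|$. Gronwall's inequality along rays gives
$$\|\tilde\psi(z)\|\le\eta e^{4|z|}\le\eta/\varepsilon<1.$$
Thus $\tilde\psi$ is holomorphic in the whole disc $|z|\le\Lambda/4$ and obeys this bound there.

Equation (15) expresses the derivatives of $\psi_k$ at $0$, up to order $2J+1$, through the initial data with $|j-k|\le J$. Therefore $\psi_k$ and $\tilde\psi_k$ agree to that order. Define
$$\Phi(z)=\mathbb Ee^{z(X_k-\mu_k)/a},\qquad\tilde\Phi(z)=\exp\int_0^z(z-w)\,e^{w/a-\varepsilon-\tilde\psi_k(w)}\,dw.$$
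By (14), $\Phi-\tilde\Phi$ vanishes at $0$ to order at least $2J$.

Both functions are holomorphic and bounded by $e^{C\Lambda^2}$ for $|z|\le\Lambda/4$. For the entire function $\Phi$, this follows from $|\Phi(z)|\le\Phi(\operatorname{Re}z)$ and Lemma 4(i). The Schwarz lemma gives
$$|\Phi(z)-\tilde\Phi(z)|\le2e^{C\Lambda^2}4^{-J}\le\varepsilon^2\qquad(|z|\le\Lambda/8).$$
The bound on $\tilde\psi$ gives
$$\log\tilde\Phi(z)=\sigma^2(e^{z/a}-1-z/a)+O(\eta e^{4|z|}).$$

Set $z=ia\theta$ and $\varphi_0(\theta)=\exp\big(\sigma^2(e^{i\theta}-1-i\theta)\big)$. We have shown that
$$\varphi(\theta)=\varphi_0(\theta)\big(1+O(\eta e^{4a|\theta|})\big)+O(\varepsilon^2)\qquad(a|\theta|\le\Lambda/8).$$
Both $\varphi$ and $\varphi_0$ satisfy (13), and $\sigma\sim a$. Hence
$$\sigma\int_{-\pi}^\pi|\varphi-\varphi_0|\,d\theta\le C\big(\eta+\Lambda\varepsilon^2+e^{-\Lambda^2/C}\big)=o(\varepsilon).$$
By Laplace's method, the integrals of $\varphi_0$ and of $|\varphi_0|$ both equal $\sqrt{2\pi}\,\sigma^{-1}(1+O(\sigma^{-2}))$, since the cubic correction is odd in $\theta$. As $\sigma^{-2}=o(\varepsilon)$, this proves (12). ∎

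### 3.4 Subsequences of linear length

When $k$ is comparable to $n$, the content product can be expanded directly.

**Proposition 5.** *Let $n\to\infty$, with $k\le n-1$ and $k/n$ bounded away from zero. Then*
$$\log\frac{p_{n,k}^2}{p_{n,k-1}p_{n,k+1}}=2\log\Big(1+\frac1k\Big)+\log\Big(1+\frac1{n-k}\Big)+o\Big(\frac1k\Big).\tag{16}$$

*Proof.* Let $m=n-k=O(k)$. For the moment we allow $m=0$. By Proposition 1,
$$p_{n,k}=\frac{n!^2}{k!^2\,m!}\ \mathbb E\,r_\nu(k),$$
where $\nu$ is a Plancherel partition of $m$.

Let $\Sigma_1$ and $\Sigma_2$ be the sum of the contents of $\nu$ and the sum of their squares. The contents are the eigenvalues of the Jucys–Murphy elements $(1\,i)+\dots+(i-1\ i)$ [17]. Taking traces in the regular representation gives
$$\mathbb E\,\Sigma_1^2=\mathbb E\,\Sigma_2=\binom m2.$$

Let $\Omega$ be the event that $\nu$ has fewer than $h=\lceil k^{3/5}\rceil$ rows and fewer than $h$ columns. Counting monotone subsequences bounds the probability of its complement by $2\binom mh/h!$. This is smaller than every negative power of $k$. The complement may be discarded, since $0\le r_\nu(k)/r(k)^m\le e^{2m/k}=O(1)$.

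On $\Omega$, Taylor's formula gives
$$W:=\log\frac{r_\nu(k)}{r(k)^m}=\frac{2\Sigma_1}{k(k+1)}-\frac{2+o(1)}{k^3}\,\Sigma_2.$$
The two terms are uniformly $O(k^{-2/5})$ and $O(k^{-4/5})$. Using the second moment of $\Sigma_1$ for the first term, we get $\mathbb E[W^2;\Omega]=O(k^{-8/5})$. By transposition symmetry, $\mathbb E[\Sigma_1;\Omega]=0$. Expanding $e^W$, we obtain
$$p_{n,k}=\frac{n!^2}{k!^2\,m!}\exp\Big(m\log r(k)-\frac{m^2}{k^3}+o\Big(\frac1k\Big)\Big).$$

Apply this formula at $k-1$, $k$ and $k+1$. At fixed $n$, the two explicit terms in the exponent have second differences $O(k^{-2})$. The factorials give the main terms of (16). ∎

**Example 2.** For $k=n-1$ we have $p_{n,n}=1$, $p_{n,n-1}=(n-1)^2$ and $4p_{n,n-2}=(n-1)^2(n-2)^2+n^2(n-3)^2$. The ratio in (16) is $2(1+2/n+O(n^{-2}))$, as the proposition requires.

### 3.5 Log-concavity

**Theorem.** *For every $\delta\in(0,2)$ there is $n_0$ such that for all $n\ge n_0$ and all $2\le k\le n-1$*
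$$p_{n,k}^2\ \ge\ \Big(1+\frac1k\Big)^{2-\delta}\Big(1+\frac1{n-k}\Big)\,p_{n,k-1}\,p_{n,k+1}.\tag{17}$$
*In particular, Chen's inequality (1) holds strictly for all sufficiently large $n$.*

*Proof.* Suppose that (17) fails along a sequence $(n,k)$ with $n\to\infty$. By Proposition 5 we must have $k=o(n)$.

The mean $\mu_k$ increases continuously from $k$ to $\infty$ as $x$ runs over $(0,\infty)$. Choose $x=a^2$ with $\mu_k=n$. By convexity of $\xi\mapsto\log\tau_k(xe^\xi)$,
$$n-k\le\log\tau_k(ex)-\log\tau_k(x)\le ex.$$
Hence $a\to\infty$ and $k=o(a^2)$. So Proposition 4 applies to $k-1$, $k$ and $k+1$ at this one value of $a$. By Lemma 4(iv), all three relative errors are $o(G_k)$. Using (4) and then (6),
$$\begin{aligned}\log\frac{p_{n,k}^2}{p_{n,k-1}p_{n,k+1}}&=G_k+\log\frac{\mathbb P(X_k=n)^2}{\mathbb P(X_{k-1}=n)\,\mathbb P(X_{k+1}=n)}\\&\ge G_k+\log\frac{\sigma_{k-1}\sigma_{k+1}}{\sigma_k^2}-o(G_k)\\&=2G_k-\tfrac12(G_{k-1}+G_{k+1})-o(G_k).\end{aligned}$$
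By Lemma 4(iv) and (ii), the last expression is $(1-o(1))G_k\ge(2-o(1))/k$. The logarithm of the factor in (17) is at most
$$\frac{2-\delta}k+\frac1{n-k}=\frac{2-\delta+o(1)}k.$$
So (17) eventually holds along the sequence, a contradiction. ∎

**Remark 2.** By (16), the exponent $2-\delta$ cannot be replaced by any number greater than $2$. For $\delta=1$ the theorem says that $p_{n,k}/\binom nk$ is log-concave. Thus the $p_{n,k}$ satisfy Newton's inequalities for large $n$.

**Corollary.** *For large $n$ the sequence $p_{n,1},\dots,p_{n,n}$ is unimodal. As $n\to\infty$,*
$$\sup_k\Big|\,n^{1/6}\frac{p_{n,k}}{n!}-F'\Big(\frac{k-2\sqrt n}{n^{1/6}}\Big)\Big|\to0.$$
*Every mode equals $2\sqrt n+(t_*+o(1))n^{1/6}$, where $t_*$ is the unique maximum point of $F'$.*

*Proof.* Unimodality follows from (1). Interpolate the values $n^{1/6}p_{n,k}/n!$ log-linearly between the points $(k-2\sqrt n)/n^{1/6}$. The resulting function is log-concave. Its integral over any interval differs from the corresponding probability by $O(\max_kp_{n,k}/n!)$.

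By [4], the rescaled length converges in law to the continuous distribution $F$. So this error tends to zero, and the normalized interpolants converge in law to $F$. Log-concave densities that converge in law to a continuous density converge uniformly [18, Proposition 2]. This proves the limit. The statement on modes follows, and $t_*$ is unique because $V>0$. ∎

## Conclusion

We have proved Chen's log-concavity conjecture for all sufficiently large $n$, over the whole range of $k$ and in the stronger form (17). The hypergeometric tau-function enters in three ways. Its Toda equation gives the variance and the continuation to complex times. Its matrix integral controls the rest of the integration circle. Its content products handle subsequences of linear length.

The compactness arguments do not give a value of $n_0$. To obtain (1) for every $n$ by this route, one would have to make Propositions 3–5 quantitative and check the remaining values. The analogous conjectures for matchings [6] and involutions [7] are not treated here.
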